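# On exponential mixing with zero entropy for stationary sequences and smooth dynamical systems

Claude

*Autonomous unpublished manuscript*

We study whether exponential mixing forces positive entropy. Dolgopyat, Kanigowski and Rodriguez Hertz proved that an exponentially mixing smooth measure is Bernoulli. For an arbitrary non-atomic invariant measure, they asked whether exponential mixing implies positive topological entropy, positive metric entropy, the K property or the Bernoulli property. We answer all four questions in the negative. Every closed manifold of dimension at least three carries a $C^\infty$ diffeomorphism of zero topological entropy with a non-atomic invariant measure that is exponentially mixing of all orders. The proof rests on a sharp criterion for stationary sequences whose separated blocks are independent. An application to sample covariances illustrates the results.

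## 1. Introduction

Let $f$ be a diffeomorphism of a closed Riemannian manifold $M$ preserving a Borel probability measure $\mu$, so that $\{\varphi\circ f^t:t\in\mathbb Z\}$ is a strictly stationary sequence for every observable $\varphi$. Let $\|\cdot\|_\gamma$ denote the Hölder norm of exponent $\gamma\in(0,1]$. The system is *exponentially mixing of order $k$* if there are $C_k<\infty$ and $\tau>0$ such that

$$\Big|\int\prod_{j=1}^k\varphi_j\circ f^{t_j}\,d\mu-\prod_{j=1}^k\int\varphi_j\,d\mu\Big|\le C_ke^{-\tau L}\prod_{j=1}^k\|\varphi_j\|_\gamma \tag{1.1}$$

for all $\varphi_1,\dots,\varphi_k$ and all $t_1<\dots<t_k$, where $L=\min_j(t_{j+1}-t_j)$. For $k=2$, this is exponential decay of covariances, and the system is simply called *exponentially mixing*.

Dolgopyat, Kanigowski and Rodriguez Hertz (2024) proved that an exponentially mixing $C^{1+\alpha}$ diffeomorphism is isomorphic to a Bernoulli shift when $\mu$ is smooth. Maldonado (2025) extended this to SRB measures. For a general non-atomic $\mu$, the former authors obtained a positive Lyapunov exponent. They asked (Question 1.4 of the arXiv version) whether $f$ must have positive topological entropy, whether $\mu$ must have positive entropy, and whether the system must be K or Bernoulli. We know of no earlier answer. In the opposite direction, Dolgopyat, Dong, Kanigowski and Nándori (2022) constructed non-Bernoulli systems with arbitrarily fast polynomial mixing, and Flaminio (1993) constructed mixing sequences of zero entropy in which any fixed number of coordinates are independent. Condition (1.1) demands control of whole blocks whose length is proportional to the lag.

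To describe such control, we use the strong mixing coefficient of Rosenblatt (1956) with a restriction on the size of the two sets, as in Li, Genton and Sherman (2008). For a strictly stationary, finite-valued sequence $Z=\{Z_t:t\in\mathbb Z\}$, put

$$\alpha_{b,k}(r)=\sup\{|P(A_1\cap A_2)-P(A_1)P(A_2)|:A_i\in\mathfrak F(E_i),\ d(E_1,E_2)\ge r\}.$$

Here $\mathfrak F(E)$ is generated by $Z_E=\{Z_t:t\in E\}$, and each $E_i$ ranges over unions of at most $k$ intervals having at most $b$ sites each. Let $g$ be a non-decreasing function from the positive integers to the positive integers. We think of $g(b)$ as the width of the corridor that makes blocks of length $b$ independent, and consider the conditions

$$\alpha_{b,1}(g(b))=0\quad\text{for all }b\ge1, \tag{C1}$$

$$\text{for every }k\text{ there is }b_k\text{ such that }\alpha_{b,k}(g(b))=0\text{ for all }b\ge b_k, \tag{C2}$$

$$\sum_{b\ge1}g(b)/b^2<\infty. \tag{C3}$$

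Let $W_n(Z)$ be the number of words of length $n$ that have positive probability. The topological entropy of the support of $Z$ is

$$h_{\rm top}(Z)=\lim_n n^{-1}\log W_n(Z)=\inf_n n^{-1}\log W_n(Z).$$

It bounds the entropy rate of $Z$ from above. We call $Z$ *$m$-dependent* if $\{Z_t:t\le0\}$ and $\{Z_t:t\ge m\}$ are independent. Thus an i.i.d. sequence has $m=1$.

The proof of Theorem 1 adapts the blocking argument of Li, Genton and Sherman (2008), Lemma A.2, which goes back to Bernstein; see Ibragimov and Linnik (1971). There, corridors are removed from the domain, and a telescoping argument factorizes the characteristic function of the remaining blocks. We use a similar factorization to construct a process. We reweight a finitely dependent sequence by a sum of products of characters of separated blocks. Each non-trivial product has mean zero as soon as one of its blocks is unobserved. The reweighting is therefore invisible on short intervals, although it forbids most long words.

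Section 2 shows that (C3) is the exact dividing line between the Bernoulli property and the possibility of zero entropy. Section 3 treats diffeomorphisms, and Section 4 applies the construction to sample covariances. The lemmas are collected in Appendix A, and the theorems are proved in Appendix B.

## 2. Stationary sequences

### 2.1. Narrow corridors

Under (C3), corridors can be removed at all large scales simultaneously while only a small fraction of the sites is lost.

**Theorem 1.** *Let $Z$ be a strictly stationary, finite-valued sequence satisfying* (C1), *and assume* (C3). *Then $Z$ is isomorphic to a Bernoulli shift. In particular, its entropy rate is positive unless $Z_0$ is constant.*

The series in (C3) is that of de Bruijn and Erdős (1952) for nearly subadditive sequences. Gangloff and Hellouin de Menibus (2019) found the same series in a topological problem, the computability of the entropy of subshifts with a gluing property.

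### 2.2. Wide corridors

Whenever (C3) fails, the conclusion of Theorem 1 fails too, even under (C2).

**Theorem 2.** *Assume that $\sum_b g(b)/b^2=\infty$. Then there is a strictly stationary sequence $Z$ with values in $\{-1,1\}$ that satisfies* (C1) *and* (C2), *in which any four distinct coordinates are independent and uniform, and for which*

$$h_{\rm top}(Z)=0.$$

For example, corridors of order $b/(\log b)^{1+\varepsilon}$ force the Bernoulli property. Corridors of order $b/\log b$ allow a sequence that is determined by its past, although its separated blocks are exactly independent.

Parity constraints at a sequence of scales are a familiar source of limited independence; see, for example, Bradley and Pruss (2009). Here the constraints must also occur with bounded gaps, in order to lower the topological entropy, and their locations must create no long-range dependence. We obtain such locations from the finitely dependent coloring of Holroyd and Liggett (2016).

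## 3. Smooth dynamical systems

### 3.1. Diffeomorphisms with a horseshoe

Let $\sigma$ be the shift on $\{-1,1\}^{\mathbb Z}$. We say that $f$ *has a horseshoe* if there are an injective map $\pi:\{-1,1\}^{\mathbb Z}\to M$ with $\pi\circ\sigma=f\circ\pi$ and constants $C<\infty$ and $\theta\in(0,1)$ such that

$$\operatorname{dist}(\pi x,\pi x')\le C\theta^\ell\quad\text{whenever }x_t=x'_t\text{ for all }|t|\le\ell. \tag{3.1}$$

The affine horseshoe of Smale (1967) is an example on a surface.

**Theorem 3.** *If $f$ has a horseshoe, then $f$ preserves a non-atomic probability measure $\mu$ such that:*

*(i) for every $\gamma\in(0,1]$, condition* (1.1) *holds for all $k\ge2$, with $\tau$ independent of $k$;*

*(ii) the restriction of $f$ to the support of $\mu$ has zero topological entropy.*

*In particular, $(f,\mu)$ has zero metric entropy and is neither K nor Bernoulli.*

### 3.2. Diffeomorphisms with zero topological entropy

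A map with a horseshoe has positive topological entropy, so Theorem 3 leaves the first of the four questions open. Its answer depends on the dimension.

**Theorem 4.** *Every closed manifold of dimension $d\ge3$ carries a $C^\infty$ diffeomorphism of zero topological entropy that preserves a non-atomic probability measure satisfying* (i) *of Theorem 3. On a closed surface, a $C^{1+\alpha}$ diffeomorphism with a non-atomic exponentially mixing measure has positive topological entropy.*

The assertion about surfaces follows directly from known results and is included to show that dimension three is optimal. By the theorems quoted in the Introduction, the measures constructed here can be neither smooth nor SRB.

## 4. Illustration

We return to the statistics studied by Li, Genton and Sherman (2008). For the sequence in Theorem 2, let

$$\widehat C_n(u)=\frac1n\sum_{t=1}^nZ_tZ_{t+u},\qquad \widehat{\mathbf G}_n=(\widehat C_n(1),\dots,\widehat C_n(v))^{\rm T}.$$

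**Corollary 1.** *For every fixed $v$, $\sqrt n\,\widehat{\mathbf G}_n\xrightarrow{d}{\rm N}_v(\mathbf 0,I_v)$ as $n\to\infty$.*

This is the limit law for independent signs. A portmanteau test based on finitely many lags therefore rejects with asymptotic probability equal to its nominal level. Yet the entropy rate is zero, so $Z_0$ is almost surely a function of $Z_{-1},Z_{-2},\dots$.

## Appendix A: Lemmas

**Lemma A.1.** *Let $Z$ be strictly stationary, finite-valued and $m$-dependent, and let $h=h_{\rm top}(Z)$. Then $Z_{E_1}$ and $Z_{E_2}$ are independent whenever $d(E_1,E_2)\ge m$, and*

$$e^{nh}\le W_n(Z)\le e^{(n+m)h}. \tag{A.1}$$

**Proof.** It suffices to consider finite sets. List $E_1\cup E_2$ in increasing order, and cut the list whenever it passes from one set to the other. Each piece is independent of all preceding pieces together. By telescoping, the pieces are jointly independent, which proves the first assertion.

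In the same way, $j$ blocks of length $n$ separated by corridors of length $m$ are independent. Hence $W_{j(n+m)}\ge W_n^j$, and letting $j\to\infty$ gives the upper bound in (A.1). The lower bound follows from the formula for $h$ as an infimum. □

**Lemma A.2.** *For every $D\in\{1,2,4,\dots\}$, there is a stationary random set $\mathcal N_D\subset\mathbb Z$, unbounded in both directions, whose consecutive points have distances in $[D,2D)$ and whose indicator sequence is $24D$-dependent.*

**Proof.** Holroyd and Liggett (2016), Theorem 1, constructed a stationary sequence $\{c_i\}$ with values in $\{1,2,3,4\}$ such that $c_i\ne c_{i+1}$ almost surely and $\{c_i:i\le0\}$ is independent of $\{c_i:i\ge2\}$. Let $e_i$ be the indicator of $c_{i-1}<c_i>c_{i+1}$. The sequence $\{e_i\}$ is stationary and $4$-dependent. A monotone run of colors has at most three steps, so consecutive indices with $e_i=1$ differ by at least $2$ and at most $6$.

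Take $\mathcal N_1=\mathbb Z$. Given $\mathcal N_D$, enumerate its points increasingly as $a_i$, with $a_0\le0<a_1$. Take $\{e_i\}$ independent of $\mathcal N_D$, and retain the points $a_i$ with $e_i=1$. Since $\{e_i\}$ is stationary, the conditional law of the retained set does not depend on the origin of the enumeration. Thus the retained set is stationary. Its gaps lie in $[2D,12D)$.

If $a_i\le0$ and $a_{i'}\ge24D$, then $i'-i\ge4$. Given $\mathcal N_D$, the retained sets in $(-\infty,0]$ and $[24D,\infty)$ are therefore independent. The conditional law of each depends only on the part of $\mathcal N_D$ in the same half-line. These two parts are independent, so the retained set is $24D$-dependent.

Finally, divide each gap, starting from its left end, into pieces of length $2D$ and one last piece with length in $[2D,4D)$. Let $\mathcal N_{2D}$ be the set of endpoints. Membership of a site is determined by the retained set within distance $12D$ of it. Hence $\mathcal N_{2D}$ is $48D$-dependent. □

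The next lemma is a finite form of the purification argument of Dvoretzky, Wald and Wolfowitz (1951).

**Lemma A.3.** *Let $\nu$ be a probability distribution on a finite set $\mathcal W$, and let $\mathcal Y$ be a set with $Q$ elements. There is a transition matrix $\kappa$ from $\mathcal W$ to $\mathcal Y$ such that*

$$\sum_x\nu(x)\kappa(x,y)=\frac1Q,\qquad\sum_x\kappa(x,y)=\frac{|\mathcal W|}{Q}\qquad(y\in\mathcal Y), \tag{A.2}$$

*and such that all but at most $2Q$ rows of $\kappa$ are point masses.*

**Proof.** The transition matrices satisfying (A.2) form a compact polytope, which contains the constant matrix $1/Q$. It is defined by non-negativity and $|\mathcal W|+2Q$ linear equations. A vertex therefore has at most $|\mathcal W|+2Q$ positive entries. Every row has at least one, so at most $2Q$ rows have more than one. □

**Lemma A.4.** *For every $\eta\in(0,1)$, there is a power of two $K=K(\eta)$ with the following property. Let $Z$ be a strictly stationary, $m$-dependent sequence with values in $\{-1,1\}$ and $h_{\rm top}(Z)\ge\eta$. Let $R$ and $N$ be powers of two with $R\ge Km$ and $N\le\sqrt R$. Then there is a strictly stationary sequence $Z'$ with values in $\{-1,1\}$ such that:*

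(S1) *for $1\le k\le N$, the sequences $Z$ and $Z'$ have the same law on every union of at most $2k$ intervals having at most $NR/k$ sites each;*

(S2) *$Z'$ is $60R$-dependent;*

(S3) *$h_{\rm top}(Z')\le h_{\rm top}(Z)-1/(KN)$.*

**Proof.** Write $h=h_{\rm top}(Z)<1$ and $W_n=W_n(Z)$. Choose a prime $q$ with $e^{\eta R/30}\le q\le2e^{\eta R/30}$. Since $R\ge K$, we can fix $K\ge36000/\eta$ so large that, for all admissible $R$ and $N$,

$$q>24N,\quad 2q^{26}\le e^{\eta R},\quad 2m+\log(26N)\le\frac{\eta R}{60},\quad\frac{\log(4R+1)}{2R}\le\frac{\eta}{36000N}. \tag{A.3}$$

*Blocks and groups.* Take $\mathcal N_{2R}$ and $\mathcal N_N$ from Lemma A.2, independent of each other and of $Z$. Enumerate $\mathcal N_{2R}$ increasingly as $a_i$, with $a_0\le0<a_1$, and define the blocks

$$B_i=\{a_i+1,\dots,a_i+R\}.$$

They are separated by corridors of at least $R\ge m$ sites. Call an index $s\in\mathcal N_N$ a *marker*. Its *group* consists of the blocks $B_i$ with $|i-s|\le12N$. Markers are at least $N$ apart, so every block belongs to at most $25$ groups.

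Let $\omega$ be the set $\mathcal N_{2R}$ with the points $a_s$, $s\in\mathcal N_N$, marked. As in Lemma A.2, $\omega$ is stationary. We first work with $\omega$ fixed.

*Labels and weights.* Apply Lemma A.3 with $\nu$ the law of $(Z_1,\dots,Z_R)$, $\mathcal W$ its support and $\mathcal Y=\mathbb F_q^{25}$. Call a word *split* if its row of $\kappa$ is not a point mass. Given $Z$, draw independent labels $y_i$ with laws $\kappa(Z_{B_i},\cdot)$. Each $y_i$ is uniform by (A.2). Put $\mathbf v(t)=(1,t,\dots,t^{24})\in\mathbb F_q^{25}$ and, for a marker $s$, define

$$S_s=\sum_{|i-s|\le12N}\mathbf v(i-s)\cdot y_i,\qquad D_s=q\,I(S_s=0)=\sum_{u\in\mathbb F_q}\chi(uS_s),$$

where $\chi$ is a non-trivial additive character of $\mathbb F_q$.

Let $E\subset\mathbb Z$ be finite, and let $\psi$ be a function of $Z_E$. Call $B_i$ *free* if $d(B_i,E)\ge m$. Let $\Gamma(E)$ be the finite set of markers whose groups contain no free block. We claim that, for every finite set of markers $\Gamma\supset\Gamma(E)$,

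$${\rm E}\Big\{\psi\prod_{s\in\Gamma}D_s\Big\}={\rm E}\Big\{\psi\prod_{s\in\Gamma(E)}D_s\Big\}. \tag{A.4}$$

Indeed, the left side is the sum over $(u_s)\in\mathbb F_q^\Gamma$ of

$${\rm E}\Big\{\psi\prod_i\chi(\mathbf w_i\cdot y_i)\Big\},\qquad \mathbf w_i=\sum_{s\in\Gamma:\,|i-s|\le12N}u_s\mathbf v(i-s).$$

Suppose that $u_s\ne0$ for some $s\notin\Gamma(E)$, and let $B_i$ be a free block in its group. The vectors in the sum defining $\mathbf w_i$ are at most $25$ rows of a Vandermonde matrix, with distinct nodes because $q>24N$. They are linearly independent, so $\mathbf w_i\ne0$. By Lemma A.1, $y_i$ is independent of $Z_E$ and the other labels together. The expectation therefore contains the factor ${\rm E}\chi(\mathbf w_i\cdot y_i)=0$. The remaining terms sum to the right side of (A.4).

Denote the common value in (A.4) by ${\rm E}_\omega\psi$. The weights are non-negative, $\Gamma(E)$ increases with $E$, and the case $E=\varnothing$ gives ${\rm E}_\omega1=1$. Thus (A.4) defines consistent finite-dimensional distributions, and hence a probability measure $P_\omega$. Let the law of $Z'$ be the average of $P_\omega$ over $\omega$. The construction commutes with translations, so $Z'$ is strictly stationary.

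**Proof of (S1).** Let $b=NR/k\ge R$. If $B_i$ is at distance less than $m$ from a given interval of at most $b$ sites, then $a_i$ lies in a fixed interval of length at most $b+3R$. The number of such blocks is at most

$$\frac{b+3R}{2R}+1\le\frac{3b}{R}=\frac{3N}{k}.$$

For a union $E$ of at most $2k$ such intervals, at most $6N$ blocks are not free. Each group has $24N+1$ blocks, so $\Gamma(E)=\varnothing$ and ${\rm E}_\omega\psi={\rm E}\psi$.

**Proof of (S2).** Let $\psi_-$ and $\psi_+$ depend on finite sets $E_-\subset(-\infty,0]$ and $E_+\subset[60R,\infty)$. A block that is not free for $E_-$ has $a_i<R$, and one that is not free for $E_+$ has $a_i>58R$. Consecutive points $a_i$ differ by less than $4R$, so a group containing blocks of both kinds also contains a block that is free for $E_-\cup E_+$. Hence

$$\Gamma(E_-\cup E_+)=\Gamma(E_-)\cup\Gamma(E_+).$$

The blocks in the groups of $\Gamma(E_-)$ lie in $(-\infty,2R)$, and those in the groups of $\Gamma(E_+)$ lie in $(58R,\infty)$. By $m$-dependence,

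$${\rm E}_\omega(\psi_-\psi_+)={\rm E}_\omega\psi_-\;{\rm E}_\omega\psi_+.$$

It remains to average over $\omega$. Let $i_-$ be the last index with $a_i<R$, and let $i_+$ be the first with $a_i>58R$. The first factor depends only on $\mathcal N_{2R}\cap(-\infty,R)$ and on the markers $s\le i_--12N$, indexed relative to $i_-$. The second depends only on $\mathcal N_{2R}\cap(58R,\infty)$ and on the markers $s\ge i_++12N$, indexed relative to $i_+$.

Since $\mathcal N_N$ is $24N$-dependent, the two factors are independent given $\mathcal N_{2R}$. Since $\mathcal N_N$ is stationary, their conditional means depend only on the respective parts of $\mathcal N_{2R}$. These parts are independent because $\mathcal N_{2R}$ is $48R$-dependent. This proves (S2).

**Proof of (S3).** Let $x$ be a word on $[1,n]$ with positive probability for $Z'$. Then $P_\omega(x)>0$ for some $\omega$. By (A.4), $x$ has positive probability for $Z$. Moreover, for each marker $s$ whose group lies in $[1,n]$, there are labels $y_i$ with $\kappa(x_{B_i},y_i)>0$ that satisfy $S_s=0$. We count the possible words $x$ by recording four pieces of information.

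First, record the restriction of $\omega$ to $[1,n]$. An interval of $2R$ sites contains at most one point, which is marked or unmarked. So there are at most $(4R+1)^{\lceil n/(2R)\rceil}$ possibilities. The groups of every twenty-fifth marker are disjoint, and the corresponding points $a_s$ are less than $200NR$ apart. For large $n$, we can therefore select, by a fixed rule, $p=\lfloor n/(300NR)\rfloor$ disjoint groups lying in $[1,n]$.

Second, for each selected group, record which block is the first on which $x$ is split, or record that there is none. This gives at most $(26N)^p$ possibilities. Call that block *distinguished*; if there is none, distinguish the last block of the group.

Third, record $x$ outside the distinguished blocks. This set consists of at most $p+1$ intervals of total length $n-pR$. By (A.1), there are at most $\exp[\{n-pR+(p+1)m\}h]$ possibilities.

Fourth, record $x$ on each distinguished block. If the word there is split, there are at most $2q^{25}\le W_R/q$ possibilities, by (A.1) and (A.3). Otherwise, no word in the group is split, and the labels of its other blocks are determined by what has been recorded. The equation $S_s=0$ then confines the last label to an affine hyperplane, which has $q^{24}$ elements. By (A.2), each label belongs to at most $W_R/q^{25}$ unsplit words. So in both cases there are at most $W_R/q\le e^{(R+m)h}/q$ possibilities.

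Multiplying these bounds and letting $n\to\infty$, we obtain

$$h_{\rm top}(Z')\le h+\frac{\log(4R+1)}{2R}-\frac{\log q-2m-\log(26N)}{300NR}.$$

By (A.3), the right side is at most $h+\eta/(36000N)-\eta/(18000N)\le h-1/(KN)$. □

**Proof of Corollary 1.** Fix real numbers $\lambda_1,\dots,\lambda_v$, and put $Y_t=\sum_{u=1}^v\lambda_uZ_tZ_{t+u}$. Since any four distinct coordinates are independent uniform signs, the $Y_t$ are centered and uncorrelated, with variance $\sum_u\lambda_u^2$.

For $k\ge3$, take $b=\max(b_k,v+1)$. By (C2), the joint cumulant of $Y_{t_1},\dots,Y_{t_k}$, where $t_1\le\dots\le t_k$, vanishes if some $t_{j+1}-t_j\ge v+g(b)$. The $k$th cumulant of $n^{-1/2}\sum_{t=1}^nY_t$ is therefore ${\rm O}(n^{1-k/2})$. The method of moments and the Cramér–Wold device give the result. □

## Appendix B: Proofs of the theorems

**Proof of Theorem 1.** For two laws on words of length $n$, let $\bar d_n$ be the smallest expected proportion of disagreements over all couplings. Let $\mathcal P$ be generated by $\{Z_t:t\le0\}$. By the very weak Bernoulli criterion (Ornstein (1974)), $Z$ is isomorphic to a Bernoulli shift if

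$$\inf_n{\rm E}\,\bar d_n\{\mathcal L(Z_1,\dots,Z_n\mid\mathcal P),\mathcal L(Z_1,\dots,Z_n)\}=0. \tag{B.1}$$

We verify (B.1) by combining blocking with the coupling of Marton (1986); compare Shields (1979).

Choose $\ell_0\ge1$ and define $\ell_{j+1}=2\ell_j+g(\ell_j)$. By (C1), an interval of length $\ell_{j+1}$ consists of two independent intervals of length $\ell_j$ and a corridor. By induction, an interval of length $n=\ell_j$ contains $J=2^j$ independent blocks of length $\ell_0$. Denote their contents by $\xi_1,\dots,\xi_J$ and their common law by $\nu$. Since $g(\ell)/\ell\le4\sum_{\ell\le b<2\ell}g(b)/b^2$, the proportion of sites in these blocks is

$$\prod_{i<j}\Big\{1+\frac{g(\ell_i)}{2\ell_i}\Big\}^{-1}\ge\exp\Big\{-2\sum_{b\ge\ell_0}\frac{g(b)}{b^2}\Big\}.$$

Given $\varepsilon\in(0,1)$, fix $\ell_0$ so that this is at least $1-\varepsilon$.

Write $H$ for Shannon entropy, $I$ for mutual information and $\bar h$ for the entropy rate of $Z$. Independence of the blocks gives

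$$\sum_{i=1}^JI(\xi_i;\mathcal P,\xi_1,\dots,\xi_{i-1})=I(\xi_1,\dots,\xi_J;\mathcal P)\le H(Z_1,\dots,Z_n)-n\bar h={\rm o}(n).$$

Given $\mathcal P$, successively couple the conditional law of $\xi_i$ given the preceding blocks maximally with $\nu$. The second components are independent with law $\nu$. By the inequalities of Pinsker and Jensen, the expected proportion of unequal blocks is at most $\{{\rm o}(n)/(2J)\}^{1/2}$. This tends to zero because $J\ge(1-\varepsilon)n/\ell_0$.

Fill in the corridors of both words according to their respective conditional laws. The resulting coupling shows that the infimum in (B.1) is at most $\varepsilon$. □

**Proof of Theorem 2.** Start with independent uniform signs and $m=1$. We modify the sequence in stages $k=2,3,\dots$, each consisting of finitely many applications of Lemma A.4. After an application with parameter $R$, we set $m=60R$.

The function $g$ is unbounded because the series diverges. At the start of stage $k$, choose $b_k$ with $g(b_k)\ge m$, taking $b_1=b_2=1$. By Lemma A.1 and the preceding stages, the current sequence satisfies

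$$\alpha_{b,k'}(g(b))=0\qquad\text{for }k'\le k\text{ and }b\ge b_{k'}. \tag{B.2}$$

We shall bring its topological entropy below $1/k$ while preserving (B.2).

Let $K=K(1/k)$, choose a power of two $R_0\ge Km$, and put $R_j=(64K)^jR_0$. Let $\beta_j$ be the least integer with $g(\beta_j)\ge60R_j$. Let $N_j$ be the least power of two with $N_j\ge k\max(1,\beta_j/R_j)$. Grouping the integers $b$ according to the size of $g(b)$ gives

$$\infty=\sum_b\frac{g(b)}{b^2}\le120R_0+\sum_{j\ge0}60R_{j+1}\frac2{\beta_j}.$$

Hence $\sum_jR_j/\beta_j=\infty$. Since $1/N_j\ge\min(1,R_j/\beta_j)/(2k)$ and $\sum_jR_j^{-1/2}<\infty$, it follows that

$$\sum_{j:\,N_j\le\sqrt{R_j}}\frac1{N_j}=\infty. \tag{B.3}$$

Go through the indices in (B.3) in increasing order, and apply Lemma A.4 with $(R,N)=(R_j,N_j)$ as long as the current topological entropy is at least $1/k$. The requirement $R\ge Km$ persists because $R_{j+1}\ge60KR_j$. By (S3) and (B.3), the procedure stops after finitely many steps.

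Each step preserves (B.2). If $b\le N_jR_j/k$, the joint law on the two sets is unchanged by (S1). Otherwise $b>\beta_j$, so $g(b)\ge60R_j$, and independence follows from (S2) and Lemma A.1.

Every step leaves unchanged the law on intervals of $R\ge m$ sites, and the successive values of $R$ increase geometrically. Each finite-dimensional distribution is therefore eventually constant. Let $Z$ be the strictly stationary limit. It inherits (B.2) for every $k$, and so satisfies (C1) and (C2). Since $k\ge2$ at every step, (S1) shows that the law of any four coordinates never changes.

Finally, let $Z^{(k)}$ be the sequence at the end of stage $k$, with its parameter $m$. All later steps preserve its words of length $m$. By (A.1),

$$h_{\rm top}(Z)\le\frac1m\log W_m(Z)=\frac1m\log W_m(Z^{(k)})\le2h_{\rm top}(Z^{(k)})<\frac2k.$$

Letting $k\to\infty$ gives $h_{\rm top}(Z)=0$. □

**Proof of Theorem 3.** Apply Theorem 2 with $g(b)=b$, and let $\mu$ be the law of $\pi(Z)$. The map $\pi$ is continuous and injective on a compact space, so it is a conjugacy onto its image. This gives (ii). By (C2), any $k$ sufficiently separated coordinates of $Z$ are independent uniform signs. Every point thus has mass at most $2^{-k}$ for all $k$, and $\mu$ is non-atomic.

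To prove (1.1), put $\ell=\lfloor L/5\rfloor$ and $b=2\ell+1$. Let $x^{(\ell)}$ agree with $x$ on $[-\ell,\ell]$ and equal $1$ elsewhere, and set $\psi_j(x)=\varphi_j(\pi x^{(\ell)})$. By (3.1),

$$\|\psi_j\|_\infty\le\|\varphi_j\|_\gamma,\qquad\|\psi_j-\varphi_j\circ\pi\|_\infty\le(C\theta^\ell)^\gamma\|\varphi_j\|_\gamma.$$

The intervals $[t_j-\ell,t_j+\ell]$ have $b$ sites and are at distances at least $L-2\ell\ge b=g(b)$. If $b\ge b_k$, then (C2) makes each $\psi_j(\sigma^{t_j}Z)$ independent of the preceding ones together. Telescoping yields

$${\rm E}\prod_{j=1}^k\psi_j(\sigma^{t_j}Z)=\prod_{j=1}^k{\rm E}\psi_j(Z).$$

The left side of (1.1) is therefore at most $2k(C\theta^\ell)^\gamma\prod_j\|\varphi_j\|_\gamma$. The finitely many values of $L$ with $b<b_k$ are covered by enlarging $C_k$. Thus (1.1) holds with $\tau=(\gamma/5)\log(1/\theta)$. □

**Proof of Theorem 4.** Let $d\ge3$ and $U=(-1,1)^d$. Smale's stretching and folding construction gives a smooth isotopy $T_u$, $0\le u\le1$, of diffeomorphisms of $\mathbb R^2$, supported in a compact subset of $(-1,1)^2$, such that $T_0$ is the identity and $T_1$ has a horseshoe in $(-1,1)^2$. Take a smooth function $\zeta:\mathbb R^{d-2}\to[0,1]$ with compact support in $(-1,1)^{d-2}$ and $\zeta(0)=1$. Then

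$$F(z,w)=(T_{\zeta(w)}z,w)$$

is a diffeomorphism of $\mathbb R^d$ equal to the identity outside $U$. Place the measure $\mu$ of Theorem 3 in the plane $w=0$, and let $\Lambda\subset U$ be its support. Then $F(\Lambda)=\Lambda$.

We remove all other recurrence in $U$ by the standard device of adding a drift. Every closed subset of $\mathbb R^d$ is the zero set of a non-negative smooth function. Choose such a function $\phi$ with zero set $\Lambda\cup(\mathbb R^d\setminus U)$, and scale it so that $|\partial\phi/\partial x_d|\le1/2$. Then $G(x)=x+\phi(x)\mathbf e_d$ is a diffeomorphism. Put $f=G\circ F$. This map is the identity outside $U$, so a coordinate chart carries it to a $C^\infty$ diffeomorphism of any closed $d$-manifold $M$. On $\Lambda$, we have $f=F$. Hence $\mu$ is invariant and satisfies (i) of Theorem 3.

Let $\nu$ be any $f$-invariant probability measure. The set $U$ is invariant, and on it $x_d\circ f-x_d=\phi\circ F\ge0$. Therefore

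$$\int_U\phi\circ F\,d\nu=\int_U(x_d\circ f-x_d)\,d\nu=0.$$

It follows that $\nu$ is carried by $\Lambda\cup(M\setminus U)$. The map $f$ has zero topological entropy on $\Lambda$ and is the identity on $M\setminus U$. Thus every invariant measure has zero entropy, and the variational principle gives $h_{\rm top}(f)=0$.

Now let $f$ be a $C^{1+\alpha}$ diffeomorphism of a closed surface, with $\mu$ non-atomic and exponentially mixing. In particular, $\mu$ is ergodic. Proposition 1.3 in the arXiv version of Dolgopyat, Kanigowski and Rodriguez Hertz (2024) states that such a measure has a positive Lyapunov exponent. Applying this also to $f^{-1}$ gives a negative exponent, so both exponents are non-zero. By Katok (1980), Section 4, a $C^{1+\alpha}$ diffeomorphism with a non-atomic ergodic measure having no zero exponent has a transverse homoclinic point, and hence positive topological entropy. □

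## References

Bradley, R.C. and Pruss, A.R. (2009). A strictly stationary, $N$-tuplewise independent counterexample to the central limit theorem. *Stochastic Process. Appl.* **119** 3300–3318.

de Bruijn, N.G. and Erdős, P. (1952). Some linear and some quadratic recursion formulas II. *Indag. Math.* **14** 152–163.

Dolgopyat, D., Dong, C., Kanigowski, A. and Nándori, P. (2022). Flexibility of statistical properties for smooth systems satisfying the central limit theorem. *Invent. Math.* **230** 31–120.

Dolgopyat, D., Kanigowski, A. and Rodriguez Hertz, F. (2024). Exponential mixing implies Bernoulli. *Ann. of Math.* **199** 1225–1292. arXiv:2106.03147.

Dvoretzky, A., Wald, A. and Wolfowitz, J. (1951). Elimination of randomization in certain statistical decision procedures and zero-sum two-person games. *Ann. Math. Statist.* **22** 1–21.

Flaminio, L. (1993). Mixing $k$-fold independent processes of zero entropy. *Proc. Amer. Math. Soc.* **118** 1263–1269.

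Gangloff, S. and Hellouin de Menibus, B. (2019). Effect of quantified irreducibility on the computability of subshift entropy. *Discrete Contin. Dyn. Syst.* **39** 1975–2000.

Holroyd, A.E. and Liggett, T.M. (2016). Finitely dependent coloring. *Forum Math. Pi* **4** e9.

Ibragimov, I.A. and Linnik, Yu.V. (1971). *Independent and Stationary Sequences of Random Variables*. Groningen: Wolters-Noordhoff.

Katok, A. (1980). Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. *Publ. Math. IHÉS* **51** 137–173.

Li, B., Genton, M.G. and Sherman, M. (2008). On the asymptotic joint distribution of sample space–time covariance estimators. *Bernoulli* **14** 228–248.

Maldonado, A. (2025). Exponentially mixing SRB measures are Bernoulli. arXiv:2504.04044.

Marton, K. (1986). A simple proof of the blowing-up lemma. *IEEE Trans. Inform. Theory* **32** 445–446.

Ornstein, D.S. (1974). *Ergodic Theory, Randomness, and Dynamical Systems*. New Haven: Yale Univ. Press.

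Rosenblatt, M. (1956). A central limit theorem and a strong mixing condition. *Proc. Natl. Acad. Sci. USA* **42** 43–47.

Shields, P.C. (1979). Almost block independence. *Z. Wahrsch. Verw. Gebiete* **49** 119–123.

Smale, S. (1967). Differentiable dynamical systems. *Bull. Amer. Math. Soc.* **73** 747–817.
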